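# Shortest Paths with Small Heaps

Claude

*Autonomous unpublished manuscript*

## Abstract

We give a deterministic algorithm that computes single-source shortest paths in an undirected graph with arbitrary nonnegative real weights in $O(m\log\log n)$ time. Weights are only added and compared. On sparse graphs, earlier algorithms in this model needed about $m\sqrt{\log n}$ time, unless the ratio of the largest to the smallest weight was restricted.

The algorithm does nearly all of its work in heaps with $O(\log n)$ items. Its main new ingredient is a way to recognize the parts of a graph whose weights never have to be placed in a global order, even approximately.

## 1 Introduction

This paper gives an $O(m\log\log n)$-time algorithm for shortest paths from one source in an undirected graph with $n$ vertices, $m$ edges and real weights. We work in the *comparison-addition model*: weights and their sums can be added and compared in constant time, and nothing else can be done with them. Indices and pointers are handled on an ordinary RAM.

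### 1.1 Better heaps and Dijkstra's algorithm

Much of the theory of heaps was developed to speed up Dijkstra's algorithm [Dij59]. Fibonacci heaps bring its running time to $O(m+n\log n)$ [FT87]. Heaps with the working-set property make it optimal on every graph, provided that the task includes listing the vertices in order of distance [HHRTT24]. Recently, Haeupler, Hladík, Rozhoň and Tarjan [HHRT26] showed that the usual working-set properties coincide. They also built a heap with the stronger stack-like property and nearly constant insertion time.

These results leave little room to improve the heap. Any algorithm that settles vertices in order of distance sorts them, and on a star this takes $\Omega(n\log n)$ comparisons. To go faster, an algorithm has to ask less of its heaps. The construction in [HHRT26] saves time by letting one heap item stand for a bundle of logarithmically many items. We ask how far a shortest-path algorithm can go with such bundles when only the distances are required.

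### 1.2 Distances without their order

Two approaches are known to beat the sorting bound with real weights.

The first builds on the component hierarchy of Thorup [Tho99], who solved the undirected problem in linear time for integer weights. Pettie and Ramachandran [PR05] adapted it to real weights. They obtain time $O(m\alpha(m,n)+\min\{n\log n,\ n\log\log r\})$, where $r$ is the ratio of the largest to the smallest weight and $\alpha$ is the inverse Ackermann function. They also show that algorithms of this type cannot avoid the second term. For unrestricted weights, the approach therefore gains nothing over Fibonacci heaps.

The second approach has no dependence on $r$. Duan, Mao, Shu and Yin [DMSY23] gave a randomized $O(m\sqrt{\log n\log\log n})$-time algorithm for undirected graphs, which Yan [Yan25] derandomized. For directed graphs, Duan, Mao, Mao, Shu and Yin [DMMSY25] obtained $O(m\log^{2/3}n)$, later improved to $O(m\sqrt{\log n\log\log n})$ [DMSY26]. Roughly, these algorithms spend $k$ local steps per vertex to divide the cost of sorting by $k$. This balance stops at $\sqrt{\log n}$, and we know of no earlier algorithm that goes below it for arbitrary real weights.

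### 1.3 Our results

**Theorem 1.1.** *There is a deterministic comparison-addition algorithm that, given a connected undirected graph with nonnegative real weights and a source $s$, computes all distances from $s$ and a shortest-path tree in $O(m\log\log n)$ time.*

This reduces the cost per edge from about $\sqrt{\log n}$ to $\log\log n$. It improves on Dijkstra's algorithm with Fibonacci heaps whenever $m=o(n\log n/\log\log n)$. On sparse graphs it matches, for all weights, the bound that [PR05] obtains for polynomially bounded $r$.

The algorithm sorts $O(m/\log n)$ numbers and makes $O(m/\log n)$ deletions from large heaps. Every other heap that it uses holds $O(\log n)$ items.

The proof relies on undirectedness. We do not know whether a similar bound holds for directed graphs, or whether $O(m+n\log\log n)$ is possible.

### 1.4 More related work

Several of our tools come from earlier work.

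- Dinitz [Din78] observed that vertices separated by heavy edges need to be ordered only approximately. Thorup [Tho99] applied this recursively, and Hagerup [Hag00] extended it to directed graphs.
- Our recursive procedure is a version of Thorup's. We make it efficient with the mass accounting and spanning-tree clustering of [PR05].
- We grow small trees as in the minimum spanning tree algorithm of Fredman and Tarjan [FT87].
- Passing a tentative distance to a nearby representative is also central to [DMSY23].

Our contribution is to leave part of the graph out of the hierarchy and to process that part out of order. This is how the algorithm escapes the lower bound of [PR05].

## 2 Technical Overview

Suppose that every edge leaving a set of vertices has weight at least $\sigma$. Then we need to know only to within a fraction of $\sigma$ when the search reaches this set. A component hierarchy uses this fact at all scales. Once the hierarchy is known, $O(\log\log n)$ time per edge is enough to compute distances.

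The expensive part is building the hierarchy, since this sorts the weights up to a factor of two. On a star with exponentially growing weights in unknown order, it takes $\Omega(n\log n)$ comparisons. Yet the distances in a star are obvious. We show that each weight is either cheap to place or does not need to be placed.

**Weights that are cheap to place.** Let $k\approx\log n$. We keep a sorted list of scales, called the *ladder*, and can afford to place $O(m/k)$ weights on it by sorting. After one weight is placed, any weight within a factor $2^{\mathrm{poly}(k)}$ of it can be placed with $O(\log k)$ comparisons. So a connected piece of the graph with $k$ similar weights is cheap. So are the edges that connect large pieces, because there are few of them.

**Weights that need no place.** What remains splits into small *groups*. A group is much heavier than the things it is attached to, and much lighter than the edges attached to it. Consider the smallest node $x$ of the hierarchy that can serve as a base for the group. There are two cases.

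- If $x$ has large extent compared with the weights of the group, then these weights are within a factor $O(n)$ of the scale of $x$. They are cheap to place after all.
- Otherwise the group is *free*, and $x$ is its *hook*. No shortest path leaves $x$ through the group and comes back.

**Processing a free group.** We run Dijkstra's algorithm inside the group twice. The first pass comes just before the hook is entered, and carries distances from heavy edges into the hook. The second comes just after the hook is finished, and carries distances back out. The vertices of the group are thus handled too early or too late. The error is small compared with every edge through which they affect the rest of the graph.

The hook itself must be entered at the right time, even if the best path to it runs through the group. To ensure this, each free vertex forwards its tentative distance along a precomputed shortest way down.

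Section 3 finds the free groups and builds the hierarchy. Section 4 computes the distances.

## 3 Deciding which weights to sort

Contract edges of weight zero, then remove loops and all but the lightest of parallel edges. We may thus assume that $G$ is simple, its weights $w(e)$ are positive, and $n\ge2$. Write $d(v)$ for the distance from $s$ to $v$.

Logarithms are binary. Let $k$ be the smallest power of two that is at least $\max\{2,\log n\}$, and let
$$R=16k .$$
Multiplying a number by $R$ takes $O(\log k)$ additions. We also use subtraction and division by four. The first is simulated by storing a difference as a pair, and the second by multiplying the other side of a comparison.

We use the following known structures.

- **Fibonacci heaps** [FT87]. Insert, find-min and decrease-key take $O(1)$ amortized time, and delete-min takes time logarithmic in the heap size. They give a minimum spanning tree of a graph with $n'$ vertices and $m'$ edges in $O(m'+n'\log n')$ time.
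- **Union-find** [Tar75]. A sequence of $q$ operations on $n$ elements takes $O((n+q)\alpha(n))$ time.
- **Lowest common ancestors** [HT84]. Queries take $O(1)$ time after linear preprocessing.
- **Split-findmin** [Gab85]; see also [PR05]. A list of $n$ keyed elements is divided into contiguous segments. One can split a segment, decrease a key, and find the segment of an element together with its minimum key. A sequence of $q$ operations takes $O((n+q)\alpha(n))$ time, and keys are only compared.

Note that $\alpha(n)=O(\log k)$.

**Roadmap.** Section 3.1 cuts the graph into small sets of vertices with a common scale. Section 3.2 collects neighboring objects of similar scale. Section 3.3 builds the ladder and the hierarchy, and Section 3.4 proves the properties that we need later.

### 3.1 Hubs, atoms and links

**Lemma 3.1.** *In $O(m\log k)$ time we can choose at most $1+2m/k$ vertices called* hubs*, including $s$, and partition the other vertices into* atoms*. Each atom $A$ has a* parent edge*, which leaves $A$ and whose weight we denote by $\theta(A)$. The following hold.*

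1. *The degrees of the vertices of $A$ sum to less than $k$.*
2. *$A$ has a spanning tree whose edges have weight at most $\theta(A)$.*
3. *Every edge leaving $A$ has weight at least $\theta(A)$.*
4. *Following parent edges from $A$ leads to a hub.*

*Proof.* Make $s$ a hub and mark it. While there is an unmarked vertex $v_1$, run Prim's algorithm from it. That is, let $e_i$ be a lightest edge leaving $\{v_1,\dots,v_i\}$, and let $v_{i+1}$ be its other end. Stop at the first $v_j$ that is marked or that brings the degree sum of $v_1,\dots,v_j$ to at least $k$. If $v_j$ is unmarked, make it a hub. Then mark $v_1,\dots,v_j$.

The heap of a run holds fewer than $k$ edges, which gives the time bound. Each new hub accounts for newly marked vertices of total degree at least $k$, which bounds the number of hubs.

For $i<j$ put $\theta_i=\max\{w(e_i),\dots,w(e_{j-1})\}$. The atoms of the run are the maximal blocks $v_a,\dots,v_b$ on which $\theta_i$ has a constant value $\theta$. For such a block, $w(e_b)=\theta$, and $w(e_{a-1})>\theta$ if $a>1$.

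Hence every edge leaving $\{v_1,\dots,v_{a-1}\}$ is heavier than $\theta$, so none of $e_a,\dots,e_b$ has an end in that set. The edges $e_a,\dots,e_{b-1}$ therefore span the atom, and we take $e_b$ as its parent edge. An edge leaving the atom leaves $\{v_1,\dots,v_b\}$ or $\{v_1,\dots,v_{a-1}\}$, which proves property 3. A parent edge leads to a later vertex of the same run or to a vertex marked earlier, which proves property 4. ∎

By property 3, the value of $\theta$ never increases along parent edges. The *territory* of a hub consists of the hub and the atoms whose parent edges lead to it. *The hub of* a vertex or atom is the hub of its territory.

Contract each territory and compute a minimum spanning tree of the result. We call its edges *links*. There are at most $2m/k$ of them. The spanning trees of the atoms, the parent edges and the links together form a spanning tree $T$ of $G$.

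Let $e$ be an edge between two territories that is not a link. Define $\mu(e)$ to be a heaviest link on the path between these territories in the minimum spanning tree. Then $w(\mu(e))\le w(e)$.

All of this takes $O(m)$ time. To find $\mu$, sort the links, build the tree of merges of Kruskal's algorithm, and use lowest common ancestors.

### 3.2 Seeds and groups

**Definition 3.2 (Items).** An *item* is an atom, or an edge of $G$ that does not lie inside an atom.

- The *value* of an atom $A$ is $\theta(A)$. The value of an edge is its weight.
- The *volume* of an atom is its degree sum. The volume of an edge is one.
- The *supports* of an edge item $e$ are the atoms containing an end of $e$, and $\mu(e)$ if it is defined. Two items are *adjacent* if one supports the other.
- For a set $\Gamma$ of items, $\mathrm{lo}(\Gamma)$ and $\mathrm{hi}(\Gamma)$ are its smallest and largest values. Its *span* is the interval $[\mathrm{lo}(\Gamma),\,R\cdot\mathrm{hi}(\Gamma)]$. The span of an item is that of its singleton.

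A support of $e$ has value at most $w(e)$. The total volume is at most $3m$. For an item other than a link, the number of adjacent items is at most three times its volume.

**Lemma 3.3.** *In $O(m\log k)$ time we can partition the items into* seeds *and* groups *with the following properties.*

1. *There are $O(m/k)$ seeds, and every link lies in a seed. Each seed comes with a spanning tree on its items in which neighboring values differ by a factor of at most $R^{2k}$.*
2. *Each group has volume less than $k$ and is connected under adjacency.*
3. *The span of a seed or group is the union of the spans of its items.*
4. *Let $y$ be an item outside a group $\Gamma$ that is adjacent to an item of $\Gamma$. Then the spans of $y$ and $\Gamma$ are disjoint. If $y$ lies in a group $\Gamma'$, then the spans of $\Gamma'$ and $\Gamma$ are disjoint.*

*Proof.* Compute the span of every item. Start with each link as a seed and each other item as a group. Two groups *conflict* if they contain adjacent items and their spans meet.

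*First phase.* We merge conflicting groups until there are none. A group whose volume reaches $k$ becomes a seed and takes no further part in this phase.

We work in rounds $j=0,\dots,\log k-1$. In round $j$, each group of volume in $[2^j,2^{j+1})$ takes a turn, unless it has been absorbed by then. In its turn it absorbs conflicting groups until it has no conflict or its volume is at least $2^{j+1}$.

We claim that after round $j$, every conflict involves a group of volume at least $2^{j+1}$. Consider two smaller groups at that time. Each of them either has volume less than $2^j$ and is unchanged since the round began, or ended its turn without conflict and is unchanged since then. If both are of the first kind, they do not conflict, by induction. Otherwise consider the one whose turn ended last. The other already had its final form at that moment, so again they do not conflict. In particular, no conflict remains after the last round.

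During a turn all other groups are unchanged. The active group scans its adjacencies, and those of each group it absorbs as long as the turn continues. It keeps the adjacencies to groups above its span in a heap ordered by the lower ends of their spans. It keeps those to groups below its span in a second heap, ordered by the upper ends. This lets it find conflicts as its span grows.

Each item is scanned at most once per round, so there are $O(m\log k)$ heap insertions. An adjacency is deleted from a heap only when its two items end up in the same set. So there are $O(m)$ deletions, each from a heap of size $O(k)$. Relabeling the smaller side of every merge costs $O(m\log k)$ in total.

*Second phase.* Suppose that a group $\Gamma$ has an item adjacent to an item $y$ of a seed, and the spans of $\Gamma$ and $y$ meet. Then add $\Gamma$ to that seed. Repeat until this no longer applies. Groups do not grow in this phase, so it suffices to examine the adjacencies of each seed item once. This takes $O(m)$ time.

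Properties 2 and 4 now hold. Property 3 holds because we only unite intervals that meet. Every seed started from a link or from a set of volume at least $k$, so there are $O(m/k)$ seeds. For the spanning trees, use the adjacencies that caused the merges. A group has fewer than $k$ items, so by property 3 the ends of its span differ by a factor less than $R^k$. This gives the bound $R^{2k}$. ∎

The *supports of a group* $\Gamma$ are the supports of its edges that lie outside $\Gamma$. Property 4 has three consequences that we use throughout.

- **(G1)** A support of $\Gamma$ has value less than $\mathrm{lo}(\Gamma)/R$. If it lies in a group $\Gamma'$, then $\mathrm{hi}(\Gamma')<\mathrm{lo}(\Gamma)/R$.
- **(G2)** An edge item outside $\Gamma$ with an end in an atom of $\Gamma$ has weight greater than $R\cdot\mathrm{hi}(\Gamma)$.
- **(G3)** If an atom or its parent edge lies in a group, then both lie in that group, since they are adjacent and have equal values. In particular, every group contains an edge.

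### 3.3 The ladder and the hierarchy

The *ladder* is an array $\sigma_1,\sigma_2,\dots$ with $\sigma_{i+1}\ge2\sigma_i$. To *rank* a seed or group, we append twice the last entry to the ladder as long as the new entry does not exceed the largest value in the set. We then find the *level* of each of its items, which is the index $j$ such that its value lies in $[\sigma_j,2\sigma_j)$.

The *hierarchy* is a rooted tree whose leaves are the hubs and the ranked atoms. We build it from the bottom up as a forest, and give each node a *mass*. A hub has mass zero. The mass of an atom is the weight of its spanning tree.

Start with an empty ladder and a one-node tree for each hub. Perform step 4 below once. Then perform the following iteration for $i=1,2,\dots$.

1. If the ladder has fewer than $i$ entries, append the smallest value of any unranked seed. If there is no such seed, stop.
2. Rank every unranked seed $\Gamma$ with $\mathrm{lo}(\Gamma)<2\sigma_i$.
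3. Make each atom of level $i$ a leaf, and join it with the tree of its hub. For each link of level $i$, join the trees of the hubs of its ends. Each set of trees joined in this way gets a new root $x$, whose children are the old roots. Put $\sigma(x)=\sigma_i$ and
$$\mathrm{mass}(x)=\sum_{y\text{ child of }x}\mathrm{mass}(y)+3\sum_e w(e),$$
where $e$ ranges over these links and the parent edges of these atoms within $x$. The items of level $i$ are now *done*.
4. While there is an undecided group $\Gamma$ whose supports are all done, *decide* it as follows. Take an end of an edge of $\Gamma$, and let $x$ be the root of the current tree that contains its hub.
   - If $\mathrm{lo}(\Gamma)\ge2\,\mathrm{mass}(x)$, declare $\Gamma$ *free* with *hook* $x$. Its items are now done.
   - Otherwise rank $\Gamma$.

For an internal node $x$, put $\nu(x)=\mathrm{mass}(x)/\sigma(x)$.

**Lemma 3.4.** *The construction has the following properties.*

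1. *Every group is decided. Every ranked item becomes done in the iteration equal to its level. The final forest is a single tree.*
2. *In step 4, the subtree of $x$ contains the hubs of all ends of edges of $\Gamma$. It also contains every ranked atom that supports $\Gamma$, and the hook of every free group that contains a support of $\Gamma$.*
3. *If $\Gamma$ is decided in iteration $i$, then $\sigma(x)=\sigma_i<\mathrm{lo}(\Gamma)/R$. If it is decided before the first iteration, then it is free and its hook is a hub.*
4. *We have $\sum_x\nu(x)\le12n$, and the construction takes $O(m\log k)$ time.*

*Proof.* The seeds still unranked after iteration $i-1$ have all their values at least $2\sigma_{i-1}$. So the ladder keeps at least doubling, and a seed ranked in iteration $i$ has all its values at least $\sigma_i$. During iteration $i$, the entries from $\sigma_i$ onward are consecutive doublings, so all these values get a level. In particular, after step 3 of iteration $i$, every link of weight less than $2\sigma_i$ is done.

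*Property 2.* Let $e$ be an edge of $\Gamma$ between two territories. Since $\mu(e)$ is done, so is every link that is no heavier. The hubs of the two ends of $e$ are therefore in one tree. The group is connected through its atoms and edges, so the hubs of all ends of its edges are in one tree.

A ranked atom that is done has been joined with the tree of its hub. If a support $A$ lies in a free group, then by (G3) the hook of that group contains the hub of $A$. So this hook is in the subtree of $x$.

*Property 3.* Suppose that $\Gamma$ is decided in iteration $i$. Its last support to become done either has level $i$, or lies in a group declared free in the same step 4. Repeating this argument, we reach an atom or link $y$ of level $i$. By (G1), the value of $y$ is less than $\mathrm{lo}(\Gamma)/R$. By property 2, the root created for $y$ in step 3 is $x$.

Before the first iteration every tree is a single hub, which has mass zero. This proves the second assertion.

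*Property 1.* By property 3, the items ranked in step 4 of iteration $i$ have level greater than $i$. So every ranked item is ranked before step 3 of its level, and becomes done there. If some group were undecided at the end, take one with the smallest $\mathrm{lo}$. By (G1) all its supports would be done, a contradiction. All links are done at the end, so the forest is a single tree.

*Property 4.* An edge of $T$ contributes at most $6\sigma(x)$ to the mass of the lowest internal node $x$ that counts it. It contributes the same amount to each ancestor, and $\sigma$ at least doubles from child to parent. Hence $\sum_x\nu(x)\le12n$.

Consider an entry of the ladder. By Lemma 3.3(3), it lies within a factor of two of the span of a ranked item, or it lies between $\sigma(x)$ and $2\,\mathrm{mass}(x)$ for some internal node $x$. An item accounts for $O(\log R)$ entries and a node $x$ for $O(\nu(x))$. So the ladder has $O(m\log k)$ entries.

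Sorting the seeds by $\mathrm{lo}$ takes $O(m)$ time. A smallest item of a seed ranked in iteration $i$ has level $i$. We find the other levels by traversing the spanning tree of the seed from this item. Each is within $O(k\log R)$ of the level of a neighbor, so exponential search finds it with $O(\log k)$ comparisons.

An item of a group ranked in iteration $i$ has level at most $i+\log(2\nu(x))+k\log R$. This is $i+O(k\log k)$, so it too is found with $O(\log k)$ comparisons. The rest is done with union-find and one counter per group. ∎

### 3.4 Free groups are close to their hooks

For a free group $\Gamma$, let $V(\Gamma)$ be the set of vertices in its atoms. We call these vertices *free*. All other vertices, including the hubs, are *ranked*. The ranked vertices *of* a node $x$ are those in the leaves of its subtree. Define
$$\delta(v)=3k\cdot\mathrm{hi}(\Gamma)\quad\text{for } v\in V(\Gamma),\qquad \delta(v)=0\quad\text{for ranked } v.$$

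A *lower end* of $\Gamma$ is an end of an edge of $\Gamma$ that is not in $V(\Gamma)$. By Lemma 3.4(2) and (G1), a lower end is of one of two kinds:

- a ranked vertex of the hook of $\Gamma$; or
- a vertex of a free group $\Gamma'$ that was decided before $\Gamma$, has $\mathrm{hi}(\Gamma')<\mathrm{lo}(\Gamma)/R$, and is hooked in the subtree of the hook of $\Gamma$.

**Lemma 3.5.** *Let $\Gamma$ be a free group.*

1. *The path in $T$ from $v\in V(\Gamma)$ toward its hub reaches its first ranked vertex within distance $2k\cdot\mathrm{hi}(\Gamma)$. This vertex belongs to the hook of $\Gamma$.*
2. *For every node $x$, the smallest subtree of $T$ that contains the ranked vertices of $x$ has weight at most $\mathrm{mass}(x)$.*
3. *Each $v\in V(\Gamma)$ is within distance $\delta(v)$ of every ranked vertex of the hook of $\Gamma$.*
4. *Any two lower ends of $\Gamma$ are at distance less than $\mathrm{lo}(\Gamma)$.*
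5. *A ranked edge with a free end $v$ has weight at least $4\delta(v)$.*

*Proof.* (1) While the path is in $V(\Gamma)$, it uses fewer than $k$ edges, each of weight at most $\mathrm{hi}(\Gamma)$. It leaves by a parent edge, which belongs to $\Gamma$ by (G3), and so it arrives at a lower end. By induction on the order of decision, the total length is at most $k\cdot\mathrm{hi}(\Gamma)+2k\cdot\mathrm{hi}(\Gamma)/R$.

(2) This is clear for leaves. Let $x$ be created in iteration $i$, and let $e$ be a link or parent edge counted in step 3 for $x$. Extend $e$ at each free end by the path from (1). By (G2), each extension has length at most $w(e)$. We get a path in $T$ of length at most $3w(e)$.

Each end of this path is a hub, or lies in a ranked atom of value at most $w(e)$. So it lies in an atom of level $i$, or in the child of $x$ that contains its hub. The paths obtained from parent edges therefore connect every atom of level $i$ to the child that contains its hub. The paths obtained from links then connect these children to each other. The claim follows by induction.

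(3) Combine (1) and (2). The hook has mass at most $\mathrm{lo}(\Gamma)/2$.

(4) By (1), every lower end is within $2k\cdot\mathrm{lo}(\Gamma)/R=\mathrm{lo}(\Gamma)/8$ of a ranked vertex of the hook. By (2), two such vertices are within $\mathrm{lo}(\Gamma)/2$ of each other.

(5) This follows from (G2), since $R=16k$. ∎

## 4 Computing the distances

**Roadmap.** Section 4.1 describes how shortest paths meet free groups. Section 4.2 states the algorithm. Section 4.3 proves it correct, and Section 4.4 implements it and completes the proof of Theorem 1.1.

### 4.1 Shortest paths and free groups

The *position* $p(v)$ of a vertex is its leaf if $v$ is ranked, and the hook of its group if $v$ is free. Let $V(x)$ be the set of vertices whose position is in the subtree of $x$.

An *arc* is an edge together with a direction. We call an arc $(u,v)$

- *inner* if $u$ and $v$ lie in the same atom, or in $V(\Gamma)$ for the same free group $\Gamma$;
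- *down* if it belongs to a free group $\Gamma$, with $u\in V(\Gamma)$ and $v\notin V(\Gamma)$;
- *up* if its reverse is down;
- *long* if it is ranked and not inner.

Any other arc belongs to a free group and joins two of its lower ends. By Lemma 3.5(4), it lies on no shortest path.

An inner arc preserves the position. For a down arc $(u,v)$, the position $p(v)$ is in the subtree of $p(u)$. Thus only down arcs and long arcs of a shortest path can enter a set $V(x)$.

**Lemma 4.1.** *The following hold on every shortest path.*

1. *An up arc is never followed by zero or more inner arcs and then a down arc.*
2. *If $(u,v)$ is long, then the lowest common ancestor $z$ of $p(u)$ and $p(v)$ is a proper ancestor of both, and $w(u,v)\ge\sigma(z)$.*

*Proof.* (1) Such a subpath would join two lower ends of one group $\Gamma$ and would have length at least $2\,\mathrm{lo}(\Gamma)$. This contradicts Lemma 3.5(4).

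(2) Suppose that one position is in the subtree of the other. The arc is not inner, so we may name its ends so that $u$ is free and $p(v)$ is in the subtree of $p(u)$. Choose a ranked vertex of $p(v)$, taking $v$ itself if it is ranked. By Lemma 3.5(3) applied to this vertex, the distance between $u$ and $v$ is at most $\delta(u)+\delta(v)$. By Lemma 3.5(5) this is less than $w(u,v)$, a contradiction.

Let $j$ be the level of the edge. After step 3 of iteration $j$, the hubs of $u$ and $v$ are in one tree. Indeed, they are equal, or the edge is a link, or its support $\mu$ is done. A ranked atom containing $u$ or $v$ has level at most $j$, so it is in this tree. The hook of a free end contains its hub, and already exists by Lemma 3.4(3). So both positions are in this tree, and $\sigma(z)\le\sigma_j\le w(u,v)$. ∎

**Shortcuts.** For a free vertex $v$, let $h(v)$ be the length of a shortest path from $v$ that uses only inner and down arcs and stops at its first ranked vertex. Let $c(v)$ be that vertex. Such a path exists by the proof of Lemma 3.5(1), and $c(v)$ is a ranked vertex of $p(v)$.

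We compute these values one group at a time, in order of decision. Within a group, initialize the values through its down arcs and run Dijkstra's algorithm on its inner arcs. This takes $O(m\log k)$ time in total.

### 4.2 The algorithm

Each vertex has a label $\ell(v)$. Initially $\ell(s)=0$ and all other labels are infinite. To *scan* $u$, we set $\ell(v)\leftarrow\min\{\ell(v),\ell(u)+w(u,v)\}$ for every neighbor $v$. Whenever the label of a free vertex $v$ decreases, we also set
$$\ell(c(v))\leftarrow\min\{\ell(c(v)),\ \ell(v)+h(v)\}.$$
A finite label is always the length of a walk from $s$, so $\ell(v)\ge d(v)$. We call the label *exact* if equality holds.

A *pass* over a free group $\Gamma$ is Dijkstra's algorithm on $V(\Gamma)$, started from the current labels. It scans each vertex of $V(\Gamma)$ once, always choosing a remaining vertex with the smallest label.

Let $\mathrm{key}(x)$ be the smallest label of a ranked vertex of $x$. Put $\tau(x)=\sigma(x)/4$ for an internal node and $\tau(x)=0$ for a leaf. If $y$ is a child of $x$, then $2\tau(y)\le\tau(x)$.

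The algorithm calls Visit(root, $\infty$), which is defined as follows.

> **Visit**$(x,B)$
>
> 1. If this is the first visit to $x$, make a pass over each group hooked at $x$, in reverse order of decision. If $x$ is internal, then set $t(x)\leftarrow\mathrm{key}(x)$.
> 2. If $x$ is a leaf: while some unsettled ranked vertex of $x$ has label less than $B$, settle and scan one with the smallest label.
> 3. If $x$ is internal: while some child is unfinished and $t(x)<B$, perform a *step*. Set $t(x)\leftarrow t(x)+\tau(x)$. List the unfinished children $y$ that have been visited before or have $\mathrm{key}(y)<t(x)$. Call Visit$(y,t(x))$ for each of them.
> 4. If all ranked vertices of $x$ are settled, make a pass over each group hooked at $x$, in order of decision. Settle the vertices of these groups and mark $x$ as finished.

By line 4, once all ranked vertices of a node are settled and its visit has returned, all of $V(x)$ is settled.

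### 4.3 Correctness

Fix a shortest-path tree $S$, directed away from $s$. Let $d_{\min}(x)$ be the smallest distance of a ranked vertex of $x$.

**Definition 4.2.** A node $x$ is *ready for $B$* if $\ell(v)$ is exact for every arc $(u,v)$ of $S$ that enters $V(x)$ and satisfies one of the following:

- the arc is down; or
- the arc is long and $d(v)-\delta(v)<B+2\tau(x)$.

The next claim is the reason for the shortcuts.

**Claim 4.3.** *If $x$ is ready for $B$ and $d_{\min}(x)<B$, then $\mathrm{key}(x)=d_{\min}(x)$.*

*Proof.* This is clear if $s\in V(x)$. Otherwise let $v$ be a ranked vertex of $x$ with $d(v)=d_{\min}(x)$. Let $v_0$ be the vertex at which the path to $v$ in $S$ last enters $V(x)$. Since $d(v_0)<B$, its label is exact. If $v_0=v$ we are done.

Otherwise all vertices of the path from $v_0$ up to but excluding $v$ are free, by the choice of $v$. Suppose that this part of the path had a long arc $(a,b)$. By Lemma 3.5(3) and (5), the ranked vertices of $p(a)$ would have distance at most $d(a)+\delta(a)<d(b)\le d(v)$. This is impossible.

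This part of the path has no up arc either. It must end with a down arc, so an up arc would contradict Lemma 4.1(1). It therefore uses only inner and down arcs, and so
$$\ell(c(v_0))\le d(v_0)+h(v_0)\le d(v).$$
Finally, $c(v_0)$ is a ranked vertex of $x$. ∎

**Lemma 4.4.** *Suppose that $x$ is ready for $B$ at the start of every call* Visit$(x,B)$ *made so far, and that $\mathrm{key}(x)<B$ at the start of the first one. Then:*

1. *every vertex of $V(x)$ that has been settled was scanned with its exact label;*
2. *when such a call returns, every ranked vertex of $x$ with distance less than $B$ is settled.*

*Proof.* We use induction on the height of $x$, and follow the four lines of the procedure.

*The first passes.* Call a free vertex *descending* if the last arc on its path in $S$ that is not inner is long or down. Otherwise that arc is up, and we call the vertex *ascending*. By Lemma 4.1(1), the tail of a down arc of $S$ is descending. We show that line 1 scans every descending vertex with position $x$ with its exact label.

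Let $\Gamma$ be hooked at $x$, and let $(u,v)$ be an arc of $S$ that enters $V(\Gamma)$.

- Suppose the arc is long. It enters $V(x)$ by Lemma 4.1(2). By Lemma 3.5(3), we have $d(v)-\delta(v)\le d_{\min}(x)\le\mathrm{key}(x)<B$. So $\ell(v)$ is exact.
- Suppose the arc is down. Either it enters $V(x)$, and then $\ell(v)$ is exact by readiness. Or $u$ lies in a group hooked at $x$ and decided after $\Gamma$. That group has already had its pass, so again $\ell(v)$ is exact.

The pass over $\Gamma$ extends these labels along the inner arcs of $S$, as required. Consequently, after line 1, every down arc of $S$ whose head is in $V(x)$ and whose tail has position $x$ or an ancestor of $x$ has an exact label at its head.

*Leaves.* Let $x$ be a leaf and let $v$ be a ranked vertex of $x$ with $d(v)<B$. The path to $v$ in $S$ starts in the leaf, or last enters it by a down arc or a long arc. A long arc enters $V(x)$, by Lemma 4.1(2). In every case the vertex of entry has an exact label. The usual argument for Dijkstra's algorithm shows that line 2 settles precisely the remaining vertices with $d(v)<B$, with exact labels.

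*Internal nodes.* We maintain the invariant that every ranked vertex of $x$ with distance less than $t(x)$ is settled. By Claim 4.3, line 1 sets $t(x)=d_{\min}(x)$, so the invariant holds initially.

Consider a step from $t<B$ to $t'=t+\tau(x)$. We claim that at the start of this step, every child $y$ is ready for $t'$. Down arcs entering $V(y)$ were handled above. Let $(u,v)$ be a long arc of $S$ that enters $V(y)$, with
$$d(v)-\delta(v)<t'+2\tau(y)\le t+2\tau(x).$$
If $u\notin V(x)$, then $\ell(v)$ is exact because $x$ is ready for $B$.

Otherwise, by Lemma 4.1(2), $p(u)$ is in the subtree of another child of $x$, and the weight $w$ of the arc is at least $\sigma(x)=4\tau(x)$. By Lemma 3.5(5), also $\delta(u)+\delta(v)\le w/2$. Hence
$$d(u)+\delta(u)=d(v)-w+\delta(u)<t+2\tau(x)+\delta(u)+\delta(v)-w\le t.$$
If $u$ is ranked, it is settled by the invariant. If $u$ is free, then by Lemma 3.5(3) all ranked vertices of $p(u)$ have distance less than $t$. So $p(u)$ is finished and $u$ is settled. In both cases $u$ was scanned with its exact label, by induction. Thus $\ell(v)$ is exact, which proves the claim.

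The calls made in this step therefore satisfy the hypothesis of the lemma. By Claim 4.3, every unfinished child with $d_{\min}(y)<t'$ is visited. By induction, the invariant holds for $t'$. The loop ends only when all children are finished or $t(x)\ge B$, which gives assertion 2.

*The last passes.* When line 4 makes a pass over $\Gamma$, every lower end of $\Gamma$ has been scanned with its exact label. Indeed, it is a ranked vertex of $x$, or lies in a group hooked strictly below $x$, or lies in a group hooked at $x$ and decided before $\Gamma$. So the head of every up arc of $S$ into $V(\Gamma)$ has an exact label. The descending vertices have had exact labels since line 1. The pass therefore scans all of $V(\Gamma)$ with exact labels. ∎

No arc enters $V(\mathrm{root})$, and the root has key zero. So Lemma 4.4 applies to Visit(root, $\infty$), and its proof shows that it applies to every recursive call.

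For an internal node $x$, the distances of its ranked vertices differ by at most $\mathrm{mass}(x)$, by Lemma 3.5(2). So $x$ is finished after $O(\nu(x))$ steps. The algorithm thus terminates with all labels exact.

### 4.4 Running time

Each leaf and each free group uses a heap with fewer than $k$ items. Each vertex is scanned at most twice. Lines 1, 2 and 4 therefore take $O(m\log k)$ time in total and cause $O(m)$ label decreases. It remains to maintain the keys and to list the children in each step.

**Clusters.** Let $x$ be an internal node, and write $\sigma=\sigma(x)$ and $\nu=\nu(x)$. If $x$ has $c$ children, then at least $c-1$ edges were counted for it in step 3, each contributing at least $3\sigma$ to its mass. So $c\le\nu$.

Choose one ranked vertex of each child as its representative. List the children in the order in which a fixed depth-first traversal of $T$ first meets their representatives. By Lemma 3.5(2), the distances in $T$ between consecutive representatives sum to at most $2\,\mathrm{mass}(x)=2\nu\sigma$.

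Cut this list greedily into *clusters*. A cluster has at most $k$ children, and the consecutive distances within it sum to at most $k\sigma$. The number $q$ of clusters is at most $1+3\nu/k$. So either $q=1$ or $q\le6\nu/k$.

One radix sort orders the children of all nodes. Each distance in $T$ is found in constant time from depths and a lowest common ancestor. Thus all clusters are built in $O(n\log k)$ time.

**Heaps.** Each cluster keeps its unvisited children in a Fibonacci heap ordered by key. A cluster is initially *closed*. The node $x$ keeps its closed clusters in another Fibonacci heap, ordered by their smallest keys. A step of $x$ does the following.

1. It removes from the heap of $x$ all clusters whose smallest key is less than $t(x)$, and declares them *open*.
2. It inspects every open cluster and removes the children with key less than $t(x)$. Empty clusters are discarded.
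3. It visits these children, and the children on a list of those visited but unfinished.

To maintain the keys, store the ranked vertices in leaf order in a split-findmin structure, with one segment for each maximal unvisited subtree. At the first visit to an internal node, after the passes of line 1, split its segment among its children and build its heaps.

When the label of a ranked vertex decreases, there are two cases. If its leaf has been visited, update the heap of that leaf. Otherwise update the split-findmin structure, which reports the affected unvisited node and its key, and then perform at most two decrease-key operations. These operations take $O(m\alpha(n))$ time in total.

**Claim 4.5.** *Excluding recursive calls and label decreases, all steps of $x$ together take $O(\nu\log k)$ time.*

*Proof.* There are $O(\nu)$ steps. Deleting children from the heaps of their clusters costs $O(\nu\log k)$. Deleting clusters from the heap of $x$ costs $O(1)$ if $q=1$, and $O(q\log n)=O(\nu)$ otherwise.

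Suppose that a child $y$ is first visited in a step with bound $t$. Then all its ranked vertices have distance less than $t+\mathrm{mass}(y)$. By Lemma 4.4, it is finished after $O(1+\mathrm{mass}(y)/\sigma)$ steps. Summed over the children, this is $O(\nu)$ visits.

Suppose that a cluster is opened in a step with bound $t$ because its child $y$ has key less than $t$. Then all representatives in the cluster have distance less than $t+\mathrm{mass}(y)+k\sigma$. So the cluster is empty after $O(k+\mathrm{mass}(y)/\sigma)$ steps. If $q\ge2$, the total number of inspections is $O(qk+\nu)=O(\nu)$. If $q=1$, it is at most the number of steps. ∎

We can now finish the proof of the main theorem.

*Proof of Theorem 1.1.* By Lemmas 3.1, 3.3 and 3.4, the hierarchy and the free groups are built in $O(m\log k)$ time. The shortcuts are computed within the same bound. By Section 4.3, Visit(root, $\infty$) computes all distances.

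By Claim 4.5 and Lemma 3.4(4), the steps of all nodes take $O(\sum_x\nu(x)\log k)=O(n\log k)$ time. All other work takes $O(m\log k)$ time, and $\log k=O(\log\log n)$.

To obtain a shortest-path tree, choose for each $v\ne s$ a neighbor $u$ with $d(u)+w(u,v)=d(v)$. The weights are positive, so these choices form a tree. Finally, expand each contracted set of zero-weight edges into a spanning tree. ∎
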